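# Canonical bases for weighted projective curves of every genus and weight type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schiffmann attached to a weighted projective line an algebra with a basis of simple perverse sheaves, and conjectured a set of topological generators. He proved the conjecture in the domestic and tubular cases. We prove it for all weights, over $\mathbb Z[v^{\pm1}]$, and prove an integral generation theorem for weighted curves of every genus. For unweighted curves of every genus we also classify the simple Eisenstein sheaves on the stack of vector bundles.

## 1. Introduction

### 1.1. The algebra

Let $C$ be a smooth connected projective curve of genus $g$ over $\overline{\mathbb F}_p$. Let $\mathbb X$ be the weighted curve (root stack) with weights $p_1,\dots,p_m\ge2$ at distinct points $x_1,\dots,x_m$ of $C$. We allow $m=0$.

Let $\Gamma$ be the numerical Grothendieck group of $\mathrm{Coh}(\mathbb X)$, with Euler form $\langle\ ,\ \rangle$. Let $\Gamma^+$ be the set of classes of sheaves, and write $\alpha\le\beta$ if $\beta-\alpha\in\Gamma^+$. Let $\delta$ be the class of the skyscraper sheaf at an ordinary point. The classes $(r,d)=r[\mathcal O]+d\delta$ are called *unramified*.

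The stack $\mathcal M_\alpha$ of sheaves of class $\alpha$ is smooth and connected. Let $\mathcal B_\alpha$ be the open substack of vector bundles, and put $\mathbf 1_\alpha=\overline{\mathbb Q}_\ell[\dim\mathcal M_\alpha]$. On the stack of pairs $G\subset F$ with $[G]=\gamma$ and $[F/G]=\beta$, consider the maps $\mathrm{pr}=F$ and $\mathrm{gr}=(F/G,G)$. Set
$$A*B=\mathrm{pr}_!\,\mathrm{gr}^*(A\boxtimes B)[-\langle\beta,\gamma\rangle].$$

A *word* is a sequence $\mathbf a=(a_1,\dots,a_s)$ in $\Gamma^+$. Its partial sums are denoted by capital letters: $A_k=a_1+\dots+a_k$. We pad words with zeros when convenient. For words with the same sum, $\mathbf a\preceq\mathbf b$ means $A_k\le B_k$ for all $k$. The *monomial*
$$M_{\mathbf a}=\mathbf 1_{a_s}*\dots*\mathbf 1_{a_1}$$
is a shift of the direct image of the constant sheaf on the stack of filtrations $F_1\subset\dots\subset F_s$ with $[F_k]=A_k$. We say that these filtrations have *type* $\mathbf a$.

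Let $\mathcal P=\bigsqcup\mathcal P_\alpha$ be the set of simple perverse constituents of monomials. These are the *simple Eisenstein sheaves*. Call an open substack $U\subset\mathcal M_\alpha$ *bounded* if it is quasi-compact. Let $K(U)$ be the free $\mathbb Z[v^{\pm1}]$-module on the $P\in\mathcal P_\alpha$ with $P|_U\ne0$, where $v$ records the shift. Then
$$\widehat K=\bigoplus_\alpha\varprojlim_U K(U)$$
is a topological algebra. Let $K^{\rm tor}$ be its part of rank zero.

For $C=\mathbb P^1$ and $\mathbb X=[X/G]$, this is the algebra $\widehat{\mathfrak U}_{\mathbb A}$ of [S1], with $\mathbb Z[v^{\pm1}]$ in place of $\mathbb C[v^{\pm1}]$. There the stacks are presented by Quot schemes.

### 1.2. Previous results

* The main theorem of [S1] (Theorem 5.1(ii)) says that $\widehat{\mathfrak U}_{\mathbb A}$ is topologically generated by its torsion part and the $\mathbf 1_{r[\mathcal O(n)]}$, provided $X$ has genus zero. This means that the star-shaped diagram of the weights has finite type. The statement for all weights is conjectured in [S1, §5.4].
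* Schiffm in [S2] extended this to $X$ of genus one, that is, to the four affine diagrams. To my knowledge no wild case was known, not even $(2,3,7)$ or $(2,2,2,2,2)$.
* For *unweighted* curves of any genus, Yuan [Y, Theorem A] recently proved that the Frobenius traces of simple Eisenstein sheaves form a topological basis of the completed spherical Hall algebra. The proof uses the geometric Langlands correspondence. Conditionally on a conjecture, [Y, Theorem B] identifies the Grothendieck group with the top Borel–Moore homology of the global nilpotent cone. These theorems treat neither weights nor generation over $\mathbb Z[v^{\pm1}]$.

### 1.3. New results

**Theorem A.**

1. *For every genus and all weights, $\widehat K$ is topologically generated over $\mathbb Z[v^{\pm1}]$ by $K^{\rm tor}$ and the constant sheaves $\mathbf 1_{(r,d)}$ of unramified class.*
2. *If $C=\mathbb P^1$, then for all weights $\widehat K$ is topologically generated over $\mathbb Z[v^{\pm1}]$ by $K^{\rm tor}$ and the $\mathbf 1_{r[\mathcal O(n)]}$, for $r\ge1$ and $n\in\mathbb Z$. This also holds over the ground field $\mathbb C$.*

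Part 2 is the conjecture of [S1, §5.4], with integral coefficients.

For $m=0$, the group $\Gamma=\mathbb Z^2$ is ordered lexicographically. Tensoring with the canonical bundle $\omega$ acts by $\tau(r,d)=(r,d+(2g-2)r)$. Call a word $J=(a_1,\dots,a_s)$ *admissible* if all its letters have positive rank and
$$a_{k+1}\le\tau a_k\qquad(1\le k<s).$$
These are the Jordan types that label components of the global nilpotent cone [Bo].

**Theorem B.** *Let $m=0$, let $g$ be arbitrary, and let $\alpha$ have positive rank. There is a bijection $J\mapsto P_J$ from admissible words with sum $\alpha$ to simple Eisenstein sheaves that are nonzero on $\mathcal B_\alpha$. On $\mathcal B_\alpha$,*
$$M_J\cong P_J\oplus(\text{a sum of shifts of }P_{J'}\text{ with }J'\succ J).$$
*On each bounded $U\subset\mathcal B_\alpha$ only finitely many $P_J$ are nonzero, and the corresponding $M_J$ form a $\mathbb Z[v^{\pm1}]$-basis of $K(U)$.*

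We do not address the presentation of $\widehat K$ by generators and relations, that is, the injectivity of the map $\Psi$ of [S1, §10]. We make no claim about characteristic cycles.

### 1.4. Method and credit

Section 3 proves Theorem B. It uses degenerate Whittaker coefficients, in the tradition of Zelevinsky, Laumon and Frenkel–Gaitsgory–Vilonen. Identity (3.2) is a version for curves of the cluster multiplication formulas of Caldero–Keller and Hubery. Proposition 3.5 overlaps with [Y, Theorem A], and we give a short independent proof from Lafforgue's theorem.

Section 4 reduces weighted curves to unweighted ones by Hecke modifications. Proposition 4.3 is modelled on cuspidal decompositions for KLR algebras (Kleshchev–Ram, Tingley–Webster). Its proof uses almost orthonormality in the manner of Kashiwara and Lusztig.

## 2. Preliminaries

### 2.1. Geometry

The following facts are standard; compare [S1, §§2–5] and [Lu, Ch. 9].

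**(a)** Bounded opens are quotients of varieties by connected linear groups. The degrees of subsheaves of their members are bounded above. If $t$ has rank zero, then $\mathcal M_t$ is bounded and $\mathcal P_t$ is finite.

The map gr is a vector bundle stack, and pr is projective over bounded opens. Hence $(A*B)|_U$ depends only on the restrictions of $A$ and $B$ to bounded opens. If $U$ consists of bundles, only the restriction of $B$ to bundles matters. By the decomposition theorem and relative hard Lefschetz [BBD], a product of members of $\mathcal P$ is a locally finite sum of shifts of members of $\mathcal P$. In such a product, $P[i]$ and $P[-i]$ have equal multiplicity.

**(b)** Every $P\in\mathcal P$ occurs in a monomial whose letters are classes of line bundles or simple sheaves. Indeed, the geometric generic point of $\mathcal M_a$ has a filtration with such factors. The corresponding proper map is therefore surjective, so its direct image contains a shift of $\mathbf 1_a$. Thus our $\mathcal P$ agrees with that of [S1].

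**(c)** Let $A$ and $B$ be sheaves with increasing filtrations. Filtered extensions of $A$ by $B$ are governed by a complex $R\mathrm{Hom}_{\rm fil}(A,B)$. This complex is an iterated extension of the $R\mathrm{Hom}(\mathrm{gr}_aA,\mathrm{gr}_bB)$ with $b\le a$, so it has cohomology only in degrees $0$ and $1$. In families, filtered extensions therefore form a vector bundle stack.

Stratifying by the types of the induced filtrations, one finds that $\mathrm{gr}_!\mathrm{pr}^*M_{\mathbf a}$ is locally a finite iterated extension of shifts of complexes $M_{\mathbf b}\boxtimes M_{\mathbf c}$. Hence, for $P\in\mathcal P$,
$$\text{every simple constituent of }\mathrm{gr}_!\mathrm{pr}^*P\text{ is }P'\boxtimes P''\text{ with }P',P''\in\mathcal P.\tag{2.1}$$

**Lemma 2.1** (cf. [S1, Cor. 9.1]). *Let $R\subset\widehat K$ be a graded subalgebra containing $K^{\rm tor}$. Suppose that $R_\alpha\to K(U)$ is onto for every $\alpha$ and every bounded $U\subset\mathcal B_\alpha$. Then $R$ is dense.*

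*Proof.* Let $U\subset\mathcal M_\alpha$ be bounded, and let $P\in\mathcal P_\alpha$ be nonzero on $U$. Let $t$ be the class of the torsion subsheaf at the generic point of the support of $P$. Then $P$ is supported on the closed locus $Z$ of sheaves having a subsheaf of class $t$. Let $Z^\circ\subset Z$ be the open part where the torsion has class exactly $t$.

Over $Z^\circ$ the map pr is a universal homeomorphism. The map $\mathrm{gr}:\mathrm{pr}^{-1}Z^\circ\to\mathcal B_{\alpha-t}\times\mathcal M_t$ is a gerbe under a vector group, because $\mathrm{Ext}^1(\text{bundle},\text{torsion})=0$. So $\mathrm{gr}^*$ and $\mathrm{gr}_!$ are inverse equivalences there, up to shift. By (2.1), the simple sheaf $P|_{Z^\circ}$ equals $(P'*T)|_{Z^\circ}$ for some $P'\in\mathcal P_{\alpha-t}$ and $T\in\mathcal P_t$.

Choose $x\in R$ agreeing with $P'$ on a bounded open of $\mathcal B_{\alpha-t}$ that contains $F/F_{\rm tor}$ for all $F\in U\cap Z^\circ$. Then $(x*T-P)|_U$ is a combination of simple sheaves supported on $Z\setminus Z^\circ$, where the torsion has larger degree. This degree is bounded on $U$, so descending induction finishes the proof. ∎

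### 2.2. Trace functions

Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Choose a model over $\mathbb F_{q_0}$ on which the $x_i$ and two further points $y,y'$ are rational. The letter $q$ runs over the powers of $q_0$.

Give each Frobenius-stable $P\in\mathcal P$ a pure Weil structure of weight zero, and let $f_P$ be its trace function over $\mathbb F_q$. Any finite subset of $\mathcal P$ becomes stable after enlarging $q_0$, and we do this without comment. Products are Tate twisted to have weight zero.

For functions in classes $\beta$ and $\gamma$, the Hall product is
$$(f*g)(F)=q^{\langle\beta,\gamma\rangle/2}\sum_{G\subset F}f(F/G)g(G).$$
Thus $f_{A*B}=\pm f_A*f_B$. The trace function of $M_{\mathbf a}$ is a nonzero multiple of $n_{\mathbf a}$, where $n_{\mathbf a}(F)$ is the number of filtrations of $F$ of type $\mathbf a$. We use the Hermitian form
$$(f,g)=\sum_F\frac{f(F)\overline{g(F)}}{|\mathrm{Aut}F|}.$$

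Let $\Delta$ be the adjoint of the product. Its components are scalar multiples of $\mathrm{gr}_!\mathrm{pr}^*$. Constituents not fixed by Frobenius contribute nothing to a trace, so (2.1) gives
$$\Delta f_P\text{ is locally a linear combination of functions }f_{P'}\otimes f_{P''}.\tag{2.2}$$

If $P$ and $P'$ are nonzero on a bounded $U$, then
$$(f_P|_U,f_{P'}|_U)\to\delta_{P,P'}\qquad(q\to\infty).\tag{2.3}$$
For varieties this is the orthogonality theorem for geometrically simple perverse sheaves of weight zero [Ka, Theorem 1.7.2]. It passes to quotients by connected groups by Lang's theorem.

**Lemma 2.2.** *Let $A$ be a product of members of $\mathcal P$, let $U$ be bounded, and let $\Sigma\subset\mathcal P$ be finite. Let $\epsilon(q)$ be the distance from $f_A|_U$ to the span of the $f_P|_U$ with $P\in\Sigma$.*

1. *If $\epsilon(q)=0$ for all large $q$, then every constituent of $A|_U$ lies in $\Sigma$.*
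2. *If $\limsup\epsilon(q)\le1$, then $A|_U$ has at most one constituent outside $\Sigma$. It occurs once and without shift.*

*Proof.* Write $f_A|_U=\sum_P c_P(q)f_P|_U$. Here $c_P(q)$ is the alternating trace of Frobenius on the spaces $V_P^i=\mathrm{Hom}(P|_U,{}^pH^iA|_U)$, and $V_P^i$ is pure of weight $i$. By (2.3),
$$\epsilon(q)^2=(1+o(1))\sum_{P\notin\Sigma}|c_P(q)|^2.$$
Let $q=q_0^n$ tend to infinity in such a way that $(\theta/|\theta|)^n\to1$ for each of the finitely many eigenvalues $\theta$ involved. Then $|c_P(q)|\sim q^{i/2}\dim V_P^i$, where $i$ is the largest index with $V_P^i\neq0$. By the symmetry of multiplicities, $i\ge0$, and $i=0$ only if $P$ occurs without shift. Both assertions follow. ∎

For a word $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_r)$ of line bundle classes and a bundle $F$, let $e_{\boldsymbol\lambda}(F)$ be the number of complete flags of *subbundles* of type $\boldsymbol\lambda$. This function has finite support.

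**Lemma 2.3.** *On a bounded $U\subset\mathcal B_\alpha$, the following families have the same span: the $e_{\boldsymbol\lambda}$; the $n_{\boldsymbol\lambda}$; and the $n_{\mathbf a}$ whose letters have rank at most one.*

*Proof.* Saturating a filtration of type $\mathbf a$ gives a complete flag, say of type $\boldsymbol\lambda$. A filtration with prescribed saturation is a collection of choices in the completed stalks of the flag, trivial at almost all points. These completed flags split, so their isomorphism classes depend only on $\boldsymbol\lambda$. Hence $n_{\mathbf a}=\sum c_{\mathbf a,\boldsymbol\lambda}e_{\boldsymbol\lambda}$ for certain constants $c_{\mathbf a,\boldsymbol\lambda}$.

Saturation raises degrees, and degrees of subsheaves are bounded above on $U$. So the sum is finite on $U$. Moreover $n_{\boldsymbol\mu}=e_{\boldsymbol\mu}+\sum_{\boldsymbol\lambda\succ\boldsymbol\mu}c_{\boldsymbol\mu,\boldsymbol\lambda}e_{\boldsymbol\lambda}$, and this system can be inverted on $U$. ∎

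A *test form* is a finite linear combination of evaluations $f\mapsto f(F)$.

## 3. Unweighted curves

In this section $m=0$, and $\alpha$ has rank $r\geq1$.

### 3.1. Whittaker coefficients

Let $J=(a_1,\dots,a_s)$ be admissible, with rank vector $\mathbf r=(r_1,\dots,r_s)$. Call $k\le s$ a *corner* if $k=1$ or $r_{k-1}>r_k$. Put
$$\mathbf r^{[k]}=(r_k,r_1,\dots,r_{k-1},r_{k+1},\dots).$$

We construct bundles $H_s\subset\dots\subset H_1$ with $[H_i]=\tau^{1-i}a_i$, each a sum of line bundles $\mathcal O(dy)$. Start with $H_s$. If $r_i>r_{i+1}$, obtain $H_i$ from $H_{i+1}$ by adding summands. If $r_i=r_{i+1}$, twist the most recently added summand by a nonnegative multiple of $y$; admissibility makes this possible. For each corner $k$, the bundle $H_k$ is a direct summand of $H_1$.

Put $G_i=H_i\otimes\omega^{i-1}$. The inclusions give injections $\phi_i:G_{i+1}\to G_i\otimes\omega$. Together they define a Higgs field $\Phi$ on $G=\bigoplus G_i$, with $\ker\Phi^k=G_1\oplus\dots\oplus G_k$.

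Let $\mathcal E_J$ be the stack of filtered bundles $E=E^1\supset\dots\supset E^{s+1}=0$ with identifications $E^i/E^{i+1}\cong G_i$. It has finite type and unipotent stabilizers. Let $\sigma_i$ be the Serre pairing of $\phi_i$ with the class of $E^i/E^{i+2}$ in $\mathrm{Ext}^1(G_i,G_{i+1})$, and put $\sigma=\sum\sigma_i$. For a nontrivial additive character $\psi$ with Artin–Schreier sheaf $\mathcal L_\psi$, define
$$W_J(A)=R\Gamma_c(\mathcal E_J,\ A|_{\mathcal E_J}\otimes\sigma^*\mathcal L_\psi),\qquad w_J(f)=\sum_{E^\bullet\in\mathcal E_J(\mathbb F_q)}\frac{\psi(\sigma(E^\bullet))f(E)}{|\mathrm{Aut}\,E^\bullet|}.$$
Then $w_J$ is a test form. By the trace formula, $w_J(f_A)$ is the trace of Frobenius on $W_J(A)$.

**Lemma 3.1.**

1. *If $W_J(M_{\mathbf b})\ne0$, then $\mathbf b\preceq J$.*
2. *If moreover $\mathbf b$ has rank vector $\mathbf r^{[k]}$ for a corner $k$, then $b_1\le\tau^{1-k}a_k$.*
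3. *The total cohomology of $W_J(M_J)$ has dimension one.*

*Proof.* Up to shift, $W_J(M_{\mathbf b})$ is the compactly supported cohomology of $\sigma^*\mathcal L_\psi$ on the stack of pairs $(E^\bullet,F_\bullet)$, where $F_\bullet$ is a filtration of $E$ of type $\mathbf b$. This filtration induces filtrations $G_i^{(\bullet)}$ on the $G_i$. Stratify by their types, and map each stratum to the scheme of such filtrations.

A fibre is the stack of iterated filtered extensions of the $G_i$. By (c) it is a tower of vector bundle stacks. Along step $i$ of the tower, $\sigma_i$ is the linear form
$$\mathrm{Ext}^1_{\rm fil}(E/E^{i+1},G_{i+1})\twoheadrightarrow\mathrm{Ext}^1_{\rm fil}(G_i,G_{i+1})\to\mathrm{Ext}^1(G_i,G_{i+1})\xrightarrow{\phi_i}\mathbb A^1.$$
Suppose some $\sigma_i$ is nonzero, and take the last such $i$. Integration along the later steps gives a shift, and integration along step $i$ gives zero.

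So a fibre can contribute only if each $\phi_i$ kills the image of $\mathrm{Ext}^1_{\rm fil}(G_i,G_{i+1})$. For every $k$, this image contains the image of $\mathrm{Ext}^1(G_i/G_i^{(k-1)},G_{i+1}^{(k)})$. By Serre duality, the filtration $G^{(k)}=\bigoplus_iG_i^{(k)}$, which has type $\mathbf b$, must then satisfy
$$\Phi\,G^{(k)}\subset G^{(k-1)}\otimes\omega.\tag{3.1}$$
Hence $G^{(k)}\subset\ker\Phi^k$. This proves 1.

In case 2, the sheaves $G^{(k)}$ and $\ker\Phi^k$ have equal rank. Applying (3.1) $k-1$ times shows that the generic fibre of $G^{(1)}$ contains that of $H_k$. Both have rank $r_k$, and $H_k$ is saturated in $G$. Therefore $G^{(1)}\subset H_k$.

If $\mathbf b=J$, then $G^{(k)}=\ker\Phi^k$, so only one fibre contributes. There $G_i$ is concentrated in filtration degree $i$. Thus $R\mathrm{Hom}_{\rm fil}(G_i,G_j)=0$ for $i<j$, and the fibre is a point. This proves 3. ∎

By part 3, exactly one constituent $P_J$ of $M_J$ satisfies $W_J(P_J)\ne0$. It occurs once, and hence without shift. By part 1,
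$$W_{J'}(P_J)=0\quad\text{unless } J\preceq J'.$$
In particular the $P_J$ are pairwise distinct. We must show that there are no other simple Eisenstein sheaves on $\mathcal B_\alpha$.

### 3.2. A symmetry for numbers of subsheaves

Let $N_\gamma(F)$ be the number of subsheaves of $F$ of class $\gamma$.

**Lemma 3.2.** *Let $h$ be a test form on $\mathcal M_\beta(\mathbb F_q)$, for any $\beta\in\Gamma^+$. If the set $\{\gamma:h(N_\gamma)\ne0\}$ is nonempty, then it has a greatest element $\gamma^+$ and a least element $\gamma^-$, and*
$$\gamma^++\tau\gamma^-=\beta.$$

*Proof.* Put $\det((r,d),(r',d'))=rd'-r'd$. We have
$$2\langle a,b\rangle=\det(a+\tau a,b),\qquad\langle a,b\rangle=-\langle b,\tau a\rangle.$$
Consider formal series $\sum_{a\in\Gamma} c_ax^a$ in which finitely many ranks occur and the degrees are bounded above. They form a ring under $x^ax^b=q^{-\det(a,b)/4}x^{a+b}$. Set
$$X_F=\sum_{G\subset F}q^{-\langle G,F/G\rangle/2}\,x^{\tau[G]-[F/G]}.$$
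The greatest exponent of $X_F$ is $\tau[F]$, and the least is $-[F]$.

*Step 1.* Let $0\to B\to E\to A\to0$ have class $\xi$. For $\phi:B\to A\otimes\omega$, put $B_\phi=\ker\phi$, $A_\phi=\operatorname{coker}\phi\otimes\omega^{-1}$ and $\kappa=[\operatorname{im}\phi]$. We claim that
$$X_E=\sum_\phi\psi(\xi\cdot\phi)\,q^{e(\phi)}X_{A_\phi}X_{B_\phi},\tag{3.2}$$
where $\xi\cdot\phi$ is the Serre pairing and
$$e(\phi)=\tfrac14\det([A_\phi],[B_\phi])+\tfrac12\langle[A_\phi]-[B],\kappa\rangle.$$

Fix $A_0\subset A$ and $B_0\subset B$, and count the $G\subset E$ with image $A_0$ and with $G\cap B=B_0$. There are $|\mathrm{Hom}(A_0,B/B_0)|$ of them if $\xi$ maps to zero in $\mathrm{Ext}^1(A_0,B/B_0)$, and none otherwise. By Serre duality and orthogonality of characters, their number is
$$q^{\langle A_0,B/B_0\rangle}\sum_\phi\psi(\xi\cdot\phi),$$
where $\phi$ runs over the maps with $B_0\subset\ker\phi$ and $\operatorname{im}\phi\subset A_0\otimes\omega$.

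Now fix $\phi$. The allowed pairs $(A_0,B_0)$ correspond to pairs of subsheaves of $A_\phi$ and $B_\phi$. Let $a_0,b_0$ be the classes of these subsheaves, and let $a_1,b_1$ be the classes of the quotients. Then $[G]=a_0+b_0+\tau^{-1}\kappa$ and $[E/G]=a_1+b_1+\kappa$. The exponent of $x$ is $a+b$, where $a=\tau a_0-a_1$ and $b=\tau b_0-b_1$. The exponent of $q$ is
$$\langle a_0+\tau^{-1}\kappa,b_1+\kappa\rangle-\tfrac12\langle G,E/G\rangle=-\tfrac12\langle a_0,a_1\rangle-\tfrac12\langle b_0,b_1\rangle-\tfrac14\det(a,b)+e(\phi).$$
This proves (3.2).

*Step 2.* For each $a\in\Gamma^+$ choose a sheaf $F_a$ of class $a$, taking a bundle when $a$ has positive rank. Let $Y_n$ be the span of all products $X_{A_1}\cdots X_{A_l}$ with $\sum\operatorname{rk}A_i\le n$. We show by induction on $n$ that $Y_n$ is spanned by the $X_{F_a}$ with $\operatorname{rk}a\le n$.

For a torsion sheaf $T$, duality of finite-length modules shows that $X_T$ is a symmetric Laurent polynomial in $x^\delta$. Hence $Y_0=\mathbb C[X_{\mathcal O_y}]$, and the case $n=0$ follows. For $n>0$ we use four consequences of (3.2). The symbol $\sim$ means proportional, with nonzero ratio, modulo products of smaller total rank.

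* If $V$ is a bundle and $T$ is torsion, then $X_{V\oplus T}$ is a nonzero multiple of $X_VX_T$, since $\mathrm{Hom}(T,V\otimes\omega)=0$.
* If $V\ne0$ is a bundle, then $X_{\mathcal O_y}X_V$ and $X_VX_{\mathcal O_y}$ are combinations of series $X_{V'}$, with $V'$ a bundle of the same rank. For the first product, apply (3.2) to a nonsplit extension of $\mathcal O_y$ by $V$. For the second, apply it to the split extension and use the previous item.
* For an exact sequence of bundles, $X_E\sim X_AX_B$, since every $\phi\ne0$ has image of positive rank.
* For a line bundle $L$ of degree $d$, the series $X_L=:X_d$ depends only on $d$. Consider the sequences $0\to L\to L(iy)\oplus L(jy')\to L(iy+jy')\to0$ with $i,j\ge0$. They give $X_dX_{d'}\sim X_{d+d'-c}X_c$ for all $c\le\min(d,d')$.

The first three items reduce any product of total rank $n$, modulo $Y_{n-1}$, to a combination of products $X_{d_1}\cdots X_{d_n}$. By the fourth, any two such products with the same total degree are proportional modulo $Y_{n-1}$. This completes the induction.

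*Step 3.* Apply $h$ to the function $F\mapsto X_F$. The exponents of the resulting series are the $\gamma+\tau\gamma-\beta$ with $h(N_\gamma)\ne0$, and $\gamma\mapsto\gamma+\tau\gamma$ is strictly increasing. By Step 2 the series is a finite sum $\sum c_aX_{F_a}$. Let $a$ be the greatest class with $c_a\ne0$. Then the extreme exponents are $\tau a$ and $-a$. So $\gamma^\pm$ exist, and
$$(1+\tau)\gamma^+-\beta=\tau a,\qquad(1+\tau)\gamma^--\beta=-a.$$
Hence $(1+\tau)(\gamma^++\tau\gamma^--\beta)=0$. Since $1+\tau$ is injective, the lemma follows. ∎

### 3.3. The Whittaker forms span

In this subsection, words have sum $\alpha$ and length $r$, with zero letters allowed. Order them totally by comparing first the rank vectors and then the degree vectors, both lexicographically. This order refines $\preceq$.

For a test form $h$ on $\mathcal B_\alpha(\mathbb F_q)$, put
$$S(h)=\{\mathbf b:h(n_{\mathbf b})\ne0\}.$$
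If $S(h)$ is nonempty, it has a greatest element, because the degrees of the partial sums are bounded above.

Take $\mathbf b\in S(h)$ and a position $j<r$. Vary $b_j$ and $b_{j+1}$, keeping their sum and all other letters fixed. Summing over the other steps of the filtration gives a test form in $F_{j+1}/F_{j-1}$, so Lemma 3.2 applies. Among the resulting words in $S(h)$, there is a word $\mathbf b^+$ with greatest $j$-th letter and a word $\mathbf b^-$ with least $j$-th letter. They satisfy
$$b^+_{j+1}=\tau b^-_j\le\tau b_j.\tag{3.3}$$
We call these two operations *raising* and *lowering* at $j$.

**Lemma 3.3.** *Let $\mathbf a$ be the greatest word of $S(h)$, with rank vector $\mathbf r$. For every $k$, the set $S(h)$ contains a word with rank vector $\mathbf r^{[k]}$ and first letter $\tau^{1-k}a_k$. Moreover, $\mathbf a$ is an admissible word followed by zeros.*

*Proof.* Put $c_l=\tau^{l-k}a_k$. For $1\le j\le k$, let $\mathbf a^j$ be the sequence whose $l$-th partial sum is $A_{l-1}+c_l$ for $j\le l\le k$, and $A_l$ otherwise. Then $\mathbf a^k=\mathbf a$, and $\mathbf a^1$ has the required form. It suffices to show that $\mathbf a^{j+1}\in S(h)$ implies $\mathbf a^j\in S(h)$.

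The letters of $\mathbf a^{j+1}$ at positions $j,j+1$ are $a_j,c_{j+1}$. If raising at $j$ leaves this word unchanged, then lowering at $j$ gives $\mathbf a^j$, by (3.3).

Otherwise, raising makes the $j$-th partial sum greater than $A_j$ and the $(j+1)$-st letter smaller than $c_{j+1}$. Continue by raising at $l=j+1,\dots,k-1$ in turn. After step $l$, the $(l+1)$-st letter is at most $c_{l+1}$, by (3.3). The $(l+1)$-st partial sum is still $A_l+c_{l+1}$, so the $l$-th is at least $A_l$. The final word lies in $S(h)$ and is $\succ\mathbf a$, a contradiction.

Finally, raising leaves $\mathbf a$ unchanged at every position, so (3.3) gives $a_{j+1}\le\tau a_j$. By the first assertion, a nonzero letter of rank zero would produce a nonzero torsion subsheaf of a bundle. So no such letter occurs. ∎

**Proposition 3.4.** *For each bounded $U\subset\mathcal B_\alpha$ there is a finite set $\mathcal J_U$ of admissible words, independent of $q$, with the following property. Every test form on $U(\mathbb F_q)$ agrees on all the $n_{\mathbf b}$ with a linear combination of the $w_J$, $J\in\mathcal J_U$.*

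*Proof.* Let $J$ be the greatest word of $S(h)$. It is admissible by Lemma 3.3. By Lemma 3.1, subtracting a suitable multiple of $w_J$ from $h$ either empties $S(h)$ or strictly lowers its greatest word. We show that this process uses only words from a finite set independent of $q$.

Let $D$ bound the degrees of subsheaves of members of $U$, and let $\mathbf r$ be the rank vector of the greatest word. Initially the following holds:

$(\ast)$ For every corner $k$ of $\mathbf r$, every $\mathbf b\in S(h)$ with rank vector $\mathbf r^{[k]}$ has $\deg b_1\le D$.

Suppose $(\ast)$ holds and the greatest word $J=(a_1,a_2,\dots)$ still has rank vector $\mathbf r$. Lemma 3.3 gives $\deg\tau^{1-k}a_k\le D$ at every corner $k$. By Lemma 3.1(2), subtracting a multiple of $w_J$ therefore preserves $(\ast)$.

By admissibility, the bound $\deg\tau^{1-k}a_k\le D$ extends to all nonzero letters. Since $\sum a_k=\alpha$, the word $J$ lies in a finite set depending only on $\alpha$, $\mathbf r$, $g$ and $D$.

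So after finitely many steps, either $S(h)$ is empty or the rank vector has dropped. The new form is supported on a bounded open that contains $U$ and the images of the $\mathcal E_J$ for $J$ in this finite set. That open can be chosen independently of $q$. There are finitely many rank vectors, so induction finishes the proof. ∎

### 3.4. Eisenstein sheaves have spherical traces

We use two theorems on unramified cusp forms of rank $n\ge2$. A function on bundles is cuspidal exactly when it is orthogonal to every Hall product of two finitely supported functions on bundles of positive rank.

* (Harder [Ha].) In each degree, cusp forms are supported on a fixed finite set.
* (Lafforgue [La, Théorème VI.9].) To a cuspidal Hecke eigenform with central character of finite order corresponds an irreducible $n$-dimensional $\ell$-adic representation of $\pi_1(C_{\mathbb F_q})$. Its Frobenius eigenvalues are the Satake parameters of the eigenform.

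**Proposition 3.5.** *If a test form on $\mathcal B_\alpha(\mathbb F_q)$ kills all the $n_{\boldsymbol\lambda}$, then it kills $f_P$ for every Frobenius-stable $P\in\mathcal P_\alpha$.*

*Proof.* Let $I$ be the space of finitely supported functions on coherent sheaves that are orthogonal to every $f_P$. By (2.2), $I$ is a two-sided ideal of the Hall algebra. We find three kinds of elements in it.

*Rank one.* Subsheaves of a line bundle are given by effective divisors. So every monomial restricts to a constant complex on the stack of line bundles of a given degree. Hence $I$ contains every function on that stack with mean zero.

*Torsion.* Each $T\in\mathcal P_{n\delta}$ occurs in $\mathbf 1_\delta^{*n}$. On the open locus of sheaves supported at $n$ distinct points, this complex is a shift of the local system attached to the regular representation of $\mathfrak S_n$. If $x$ is a closed point of degree $n$, then Frobenius at $\mathcal O_x$ is an $n$-cycle. Hence $[\mathcal O_x]-[\mathcal O_{x'}]\in I$ whenever $\deg x=\deg x'$, where brackets denote characteristic functions.

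*Cusp forms.* Let $\varphi$ be a finitely supported function on bundles of a given class, of rank $n\ge2$. A nonsplit extension of $\mathcal O_x$ by a bundle is a bundle. Therefore
$$[\mathcal O_x]*\varphi=c\,T_x\varphi+c'\,\varphi*[\mathcal O_x].$$
Here $T_x$ is the first Hecke operator, $c\neq0$, and $c,c'$ depend on $x$ only through $\deg x$. Thus $(T_x-T_{x'})\varphi\in I$ whenever $\deg x=\deg x'$.

Suppose that the cusp forms of some class are not all in $I$. Choose a nonzero cusp form $\varphi$ of that class orthogonal to the cusp forms that lie in $I$. Hecke operators and their adjoints preserve cusp forms, so $(T_x^*-T_{x'}^*)\varphi=0$ whenever $\deg x=\deg x'$. Extend $\varphi$ periodically under tensoring with $\mathcal O(y)$, and expand it in Hecke eigenforms. Lafforgue's theorem then gives an irreducible representation $\varrho$ of dimension $n$ for which $\operatorname{tr}\varrho(\mathrm{Fr}_x)$ depends only on $\deg x$.

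Let $u$ lie in the geometric fundamental group. By the Chebotarev theorem for function fields, in any finite quotient of $\pi_1(C_{\mathbb F_q})$ the elements $u$ and $1$ are Frobenius elements of closed points of one common degree. By continuity, $\operatorname{tr}\varrho(u)=n$. The restriction of $\varrho$ to the geometric fundamental group is semisimple, so it is trivial. Thus $\varrho$ factors through $\widehat{\mathbb Z}$, which contradicts irreducibility. Hence $I$ contains the cusp forms of every class of rank at least two.

*Conclusion.* In each class of rank at least two, products and cusp forms together span the finitely supported functions on bundles. Indeed, a function orthogonal to both is cuspidal, hence finitely supported, hence orthogonal to itself. By induction on the rank, every finitely supported function $h$ on bundles can be written as $h=h_1+h_2$, with $h_1$ in the span of the $e_{\boldsymbol\lambda}$ and with $h_2\in I$ supported on bundles.

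Let $h$ represent the given test form. Both $h$ and $h_2$ are orthogonal to all the $n_{\boldsymbol\lambda}$. By Lemma 2.3 they are orthogonal to all the $e_{\boldsymbol\lambda}$. So $(h_1,h_1)=0$, and $h\in I$. ∎

### 3.5. Proof of Theorem B

Let $U\subset\mathcal B_\alpha$ be bounded, and let $P\in\mathcal P_\alpha$ be nonzero on $U$. Suppose that $P\ne P_J$ for all $J\in\mathcal J_U$. By (2.3), for large $q$ there is a test form $h$ on $U(\mathbb F_q)$ with
$$h(f_P)=1,\qquad h(f_{P_J})=0\quad(J\in\mathcal J_U).$$
By Propositions 3.4 and 3.5, $h$ agrees with some $\sum_{J\in\mathcal J_U}c_Jw_J$ on all these trace functions. Not all $c_J$ vanish, since $h(f_P)=1$. Choose $J$ maximal with $c_J\ne0$. Then
$$0=h(f_{P_J})=c_J\,w_J(f_{P_J}).$$
The right side is nonzero because $W_J(P_J)$ is one-dimensional. This is a contradiction.

So the $P_J$ exhaust the simple Eisenstein sheaves on $\mathcal B_\alpha$, and only finitely many are nonzero on $U$. If $P_{J'}$ occurs in $M_J$, then $W_{J'}(M_J)\ne0$, so $J\preceq J'$. This gives the stated decomposition. The basis assertion follows by inverting a finite unitriangular matrix over $\mathbb Z[v^{\pm1}]$. ∎

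## 4. Weighted curves

### 4.1. Unramified classes

For $j=(i,l)$ with $l\in\mathbb Z/p_i$, let
$$S_j=\mathcal O(lx_i/p_i)\big/\mathcal O((l-1)x_i/p_i).$$
This is a simple sheaf. Write $\alpha_j$ for its class, and $j-1$ for $(i,l-1)$. Define linear forms on $\Gamma$ by
$$\nu_j(\beta)=\langle\beta,\alpha_j\rangle,\qquad\rho(\beta)=\sum_{i}\sum_{l\ne0}\nu_{(i,l)}(\beta).$$
Near $x_i$, a bundle $F$ is isomorphic to $\bigoplus_l\mathcal O(lx_i/p_i)^{\oplus\nu_{(i,l)}(F)}$. Therefore
$$\rho(F)\ge0\text{ for every bundle }F,\text{ with equality exactly when }[F]\text{ is unramified}.\tag{4.1}$$
In the case of equality, $F$ is pulled back from $C$. So for unramified $\gamma$, the stack $\mathcal B_\gamma$ is the same for $\mathbb X$ and for $C$.

**Lemma 4.1.** *Let $\gamma$ be unramified. On $\mathcal B_\gamma$, the monomials with unramified letters are the same for $\mathbb X$ and for $C$, and so are the simple Eisenstein sheaves.*

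*Proof.* A subsheaf of unramified class in a bundle is pulled back from $C$. This gives the first assertion and one inclusion in the second.

Conversely, let $U\subset\mathcal B_\gamma$ be bounded, and let $\mathbf a$ be a word for $\mathbb X$ with letters of rank at most one. By (4.1), $e_{\boldsymbol\lambda}$ vanishes on $U$ unless every $\lambda_k$ is unramified. Apply Lemma 2.3, first on $\mathbb X$ and then on $C$. It shows that $n_{\mathbf a}|_U$ lies in the span of the traces of the simple Eisenstein sheaves of $C$. By Theorem B, only finitely many of these are nonzero on $U$. Now apply Lemma 2.2(1). ∎

### 4.2. Every Eisenstein sheaf comes from an unramified one

**Proposition 4.2.** *For each $r\ge1$ there is a finite set $\mathcal D_r$ of products of the $\mathbf 1_{\alpha_j}$, depending only on $r$ and the weights, with the following property. Every $P\in\mathcal P$ of rank $r$ that is nonzero on bundles occurs in $E*Q$, for some $E\in\mathcal D_r$ and some $Q\in\mathcal P$ of unramified class.*

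*Proof.* For a function $f$ on bundles, put
$$(D_jf)(F)=\sum_{G\subset F,\ F/G\cong S_j}f(G).$$
Up to a nonzero scalar, this is the effect of $\mathbf 1_{\alpha_j}*{-}$ on traces.

Complete flags of $G$ and of $F$ correspond under saturation. Fix a flag of $F$ of type $\boldsymbol\mu$. Up to scalars, the number of maps $F\to S_j$ that vanish on $F_{k-1}$ but not on $F_k$ is $\nu_j(\mu_k)\,q^{\sum_{l>k}\nu_j(\mu_l)}$. Hence
$$D_je_{\boldsymbol\lambda}=\sum_{k:\ \nu_{j-1}(\lambda_k)=1}q^{\sum_{l>k}\nu_j(\lambda_l)}\,e_{(\lambda_1,\dots,\lambda_k+\alpha_j,\dots,\lambda_r)}.\tag{4.2}$$

Let $V$ be the free $\mathbb Z[\mathsf q]$-module on all $r$-tuples of line bundle classes. Let $z_k$ act by adding $\delta$ to $\lambda_k$. Then $V$ is free of finite rank over
$$\Lambda=\mathbb Z[\mathsf q][z_1^{\pm1},\dots,z_r^{\pm1}].$$
Formula (4.2), with $\mathsf q$ in place of $q$, defines $\Lambda$-linear operators $D_j$ on $V$. Put $u=([\mathcal O],\dots,[\mathcal O])$. The submodule $\Lambda u$ is spanned by the unramified tuples.

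Specialize $\mathsf q$ to $1$ and the $z_k$ to distinct nonzero complex numbers. Then $V$ becomes $\bigotimes_{i,k}\mathbb C^{p_i}$. For fixed $i$, the $D_{(i,l)}$ become the standard generators of $\mathfrak n^-\oplus z\,\mathfrak{sl}_{p_i}[z]$, acting by evaluation at $z_1,\dots,z_r$. By interpolation, this Lie algebra maps onto $\mathfrak{sl}_{p_i}^{\oplus r}$. So the specialized module is irreducible, and finitely many products $D_{\mathbf j}$ of the $D_j$ carry $u$ to a basis of it.

Let $\mathcal D_r$ consist of the corresponding products of the $\mathbf 1_{\alpha_j}$. Taking a determinant, we obtain $0\ne d\in\Lambda$ with
$$dV\subset\sum_{\mathbf j}D_{\mathbf j}\Lambda u.$$
For all large $q$, the Laurent polynomial $d(q,z)$ is nonzero.

Let $U\subset\mathcal B_\alpha$ be bounded, with $\operatorname{rk}\alpha=r$. Let $h$ be a test form on $U(\mathbb F_q)$ that kills all the $D_{\mathbf j}e_{\boldsymbol\mu}$ with $\boldsymbol\mu$ unramified. For any $\boldsymbol\lambda$, the series
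$$\sum_{n\in\mathbb Z^r}h(e_{z^n\boldsymbol\lambda})\,z^{-n}$$
is then annihilated by $d(q,z)$. On its support, all the partial sums $n_1+\dots+n_k$ are bounded above. So it is a monomial times a power series in $z_1/z_2,\dots,z_{r-1}/z_r,z_r$. Such series form an integral domain, so the series is zero.

Thus every $e_{\boldsymbol\lambda}|_U$ lies in the span of the $D_{\mathbf j}e_{\boldsymbol\mu}|_U$ with $\boldsymbol\mu$ unramified. Let $\mathbf a$ have letters of rank at most one. By Lemma 2.3, $n_{\mathbf a}|_U$ lies in the span of the traces of the $(E*Q)|_U$, with $E\in\mathcal D_r$ and $Q$ of unramified class. Only finitely many $Q$ matter, by (a), Lemma 4.1 and Theorem B. Lemma 2.2(1) completes the proof. ∎

### 4.3. A Hecke modification has at most one new constituent

**Proposition 4.3.** *Let $\gamma$ be unramified of positive rank, and let $t$ have rank zero. Let $Q\in\mathcal P_\gamma$ and $T\in\mathcal P_t$, and let $U\subset\mathcal B_{\gamma+t}$ be bounded. Let $\Sigma$ be the finite set of constituents on $U$ of the products*
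$$T_1*T_2*Q,\qquad T_1\in\mathcal P_{t-l\delta},\quad T_2\in\mathcal P_{l\delta},\quad l\ge1.$$
*Then $(T*Q)|_U$ has at most one constituent outside $\Sigma$. It occurs once and without shift.*

*Proof.* For $0\le\eta\le t$, let $\mathcal T_\eta$ be the span of the traces of the members of $\mathcal P_\eta$. These spaces are closed under products, and under $\Delta$ by (2.2). Put
$$\mathcal I=\sum_{0<\eta\le t,\ \rho(\eta)\le0}\mathcal T_{t-\eta}*\mathcal T_\eta\ \subset\ \mathcal T_t.$$
Let $a$ be the component of $f_T$ orthogonal to $\mathcal I$. For $\eta$ as in the sum, $\Delta_{t-\eta,\eta}a$ lies in $\mathcal T_{t-\eta}\otimes\mathcal T_\eta$ and is orthogonal to that space. Hence
$$\Delta_{t-\eta,\eta}\,a=0\qquad\text{if }\eta\ne0\text{ and }\rho(\eta)\le0.\tag{4.3}$$

Choose a bounded $U'\subset\mathcal B_\gamma$ containing all subsheaves of class $\gamma$ of members of $U$. Let $b$ be $f_Q|_{U'}$, extended by zero. We compute the norm of $a*b$ on the whole stack of coherent sheaves. Green's theorem ([Gr]; [S3, Lecture 1]) gives
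$$\Delta_{t,\gamma}(a*b)=\sum_{0\le\eta\le t}q^{\langle\eta,\eta\rangle}\,(\Delta_{t-\eta,\eta}a)*(\Delta_{\eta,\gamma-\eta}b),$$
with componentwise multiplication on the right.

If $\Delta_{\eta,\gamma-\eta}b\ne0$, then $\gamma-\eta$ is the class of a subsheaf of a bundle. Then $\rho(\eta)\le0$ by (4.1). By (4.3), only the term $\eta=0$ survives, and it equals $a\otimes b$. Using (2.3), we obtain
$$\|a*b\|=\|a\|\,\|b\|\le\|f_T\|\,\|b\|\le1+o(1).\tag{4.4}$$

On $U$, the difference $f_T*f_Q-a*b$ is a combination of functions $f_{T_1}*f_{T_2}*f_Q$, where $T_2$ has class $\eta\ne0$ with $\rho(\eta)\le0$. Such a function vanishes on bundles unless $\gamma+\eta$ is the class of a bundle. In that case (4.1) forces $\gamma+\eta$ to be unramified, so $\eta=l\delta$ with $l\ge1$.

The difference therefore lies in the span of the $f_P|_U$ with $P\in\Sigma$. By (4.4), Lemma 2.2(2) applies. ∎

## 5. Proof of Theorem A

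Let $R$ be the subalgebra generated by $K^{\rm tor}$ and the constant sheaves listed in the relevant part of the theorem. By Lemma 2.1, it suffices to show that $R_\alpha\to K(U)$ is onto for every bounded $U\subset\mathcal B_\alpha$.

**Unramified classes.** For part 1, this follows from Theorem B and Lemma 4.1.

For part 2, $U$ has finitely many points, each with connected automorphism group. So its simple perverse sheaves are the sheaves $\mathrm{IC}(F)$ attached to these points. Write $F=\bigoplus_k\mathcal O(n_k)^{\oplus r_k}$ with $n_1>n_2>\cdots$, and put $a_k=r_k[\mathcal O(n_k)]$. The bundle $F$ has exactly one filtration of type $\mathbf a$. Every other bundle with such a filtration has a strictly higher Harder–Narasimhan polygon. Hence $M_{\mathbf a}|_U$ is the sum of $\mathrm{IC}(F)$ and shifts of sheaves $\mathrm{IC}(F')$ with higher polygons. Descending induction gives surjectivity, as in [S1].

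**Arbitrary classes.** Let $P\in\mathcal P_\alpha$ be nonzero on $U$. By Proposition 4.2, $P$ occurs in some product $T*Q$, where $T\in\mathcal P_t$ has rank zero and $Q$ has unramified class. Let $\ell(P)$ be the least possible value of $\deg t$. We argue by induction on $\ell(P)$.

Choose $T$ and $Q$ attaining the minimum, and let $\Sigma$ be as in Proposition 4.3. The constituents of $T_2*Q$ have unramified class. So every $P'\in\Sigma$ has $\ell(P')<\ell(P)$, and in particular $P\notin\Sigma$. Proposition 4.3 gives, in $K(U)$,
$$P=T*Q-\sum_{P'\in\Sigma}c_{P'}(v)P',\qquad c_{P'}\in\mathbb N[v^{\pm1}].$$
By the unramified case, $Q$ agrees with an element of $R$ on any given bounded open of bundles. Hence $(T*Q)|_U$ lies in the image of $R$. By induction, so do all the $P'\in\Sigma$, and therefore so does $P$. This proves both parts over $\overline{\mathbb F}_p$.

**Part 2 over $\mathbb C$.** Lemma 2.1 and the two arguments just given for part 2 are valid over $\mathbb C$. It remains to transfer Propositions 4.2 and 4.3.

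We use the specialization principle of [BBD, §6.1 and 6.2.6]. Finitely many complex varieties, maps and complexes of geometric origin can be specialized to some $\overline{\mathbb F}_p$, compatibly with finitely many sheaf operations. The specialization preserves perversity, simplicity and non-isomorphism of the constituents.

Fix $U$, cut out by a bound on the degrees of subsheaves and presented by a Quot scheme. For a given monomial, Proposition 4.2 on $U$ concerns that monomial and finitely many products $E*\mathrm{IC}(F)$. Here $E\in\mathcal D_r$, and $F$ runs over a finite set of splitting types that does not depend on the field. Proposition 4.3 concerns $Q$, the constituents of the finitely many monomials of classes $\le t$, and finitely many products of these.

In each case the finite list is fixed before specializing. So both propositions hold over $\mathbb C$, and the proof is complete. ∎

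## References

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[Bo] T. Bozec, *Irreducible components of the global nilpotent cone*, Int. Math. Res. Not. (2022).

[Gr] J. A. Green, *Hall algebras, hereditary algebras and quantum groups*, Invent. Math. 120 (1995), 361–377.

[Ha] G. Harder, *Chevalley groups over function fields and automorphic forms*, Ann. of Math. 100 (1974), 249–306.

[Ka] N. Katz, *Moments, Monodromy, and Perversity*, Ann. of Math. Studies 159, 2005.

[La] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002), 1–241.

[Lu] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.

[S1] O. Schiffmann, *Canonical bases of loop algebras via Quot schemes, I*, arXiv:math/0404032.

[S2] O. Schiffmann, *Canonical bases and moduli spaces of sheaves on curves*, Invent. Math. 165 (2006), 453–524. See also arXiv:math/0408401.

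[S3] O. Schiffmann, *Lectures on Hall algebras*, arXiv:math/0611617.

[Y] J. Yuan, *Eisenstein sheaves, Hall categories, and Canonical bases*, arXiv:2612.17021.
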